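\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\End}{end}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}
\newcommand{\PP}{\mathbb P}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{An Eisenbud-Goto Bound for the Stabilization\\ of the Regularity of Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I$ be an ideal of finite colength in a polynomial ring in $n$ variables over any field, minimally generated by $\mu$ forms of degree $d$. We prove that the Castelnuovo-Mumford regularity of $I^m$ is a linear function of $m$ for $m\geq d^{n-1}-\mu+n$. The leading term is optimal for every $n$, and the result contains the Eisenbud-Goto conjecture for all isomorphic projections of Veronese varieties. For a graded module $M$ with $M/IM$ of finite length we prove a bound with leading term $\deg M\cdot d^{\dim M-1}$. Finally, we show that a bound of this order fails when the generators have different degrees, although a polynomial bound survives.
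\end{abstract}

\section*{Introduction}

Let $S$ be a standard graded algebra over a field $k$, with homogeneous maximal ideal $\gm$, and let $M$ be a finitely generated graded $S$-module. Writing $\End$ for the top nonzero degree of a graded module, we have $\reg M=\max_i\{\End H^i_\gm(M)+i\}$. Our starting point is due to Cutkosky-Herzog-Trung [1999], Kodiyalam [2000] and Trung-Wang [2005].

\begin{theorem}
If $I$ is a homogeneous ideal that is not nilpotent on $M$, there are integers $d,e$ such that $\reg I^mM=dm+e$ for $m\gg0$.
\end{theorem}

Let $m_0$ be the least positive integer from which this formula holds. How large can $m_0$ be? We work mainly under the hypothesis
$$
(*)\quad\hbox{$I$ is generated by forms of degree $d$, and $M/IM$ has finite length.}
$$
The slope is then this same $d$, and Eisenbud-Harris [2010] describe $e$ in terms of the fibers of the morphism defined by $I$. The following is known about $m_0$.

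\begin{itemize}
\item The main theorem of Eisenbud-Ulrich [2012] bounds $m_0$, under $(*)$ and for $M$ generated in one degree, in terms of $\reg M$ and the first local cohomology of a strand of the Rees module. Chardin [2015] extends this to all $\gm$-primary ideals of a polynomial ring; see also Bisui-H\`a-Thomas [2020]. These results do not say how large the invariants of the Rees module can be.
\item Numerical bounds are known for $\gm$-primary monomial ideals (Berlekamp [2012]) and, in characteristic zero, for linearly presented $\gm$-primary ideals (Yang [2026]). Trung-Zhu [2026] treat the analogous problem for integral closures of powers.
\item If $M=S=k[x_0,\dots,x_r]$ and $e=0$, then $I$ embeds $\PP^r$ as a variety $X$ of degree $d^r$, and $m_0$ is the degree from which hypersurfaces cut out complete linear series on $X$. The conjecture of Eisenbud-Goto [1984] predicts $m_0\leq\deg X-\codim X$. This is known for $r=1$ (Gruson-Lazarsfeld-Peskine [1983]), for $r=2$ in characteristic zero (Lazarsfeld [1987]), and for monomial embeddings (Herzog-Hibi [2003]). Kwak [2000] comes within an additive constant in some further low dimensions. In arbitrary dimension, the bounds for smooth complex varieties of Mumford (see Bayer-Mumford [1993]) and Kwak-Park [2020] are about $(r+1)d^r$ and $rd^r$. For singular varieties the conjecture is false (McCullough-Peeva [2018]).
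\end{itemize}

In Section 1 we replace the cohomological bound of Eisenbud and Ulrich by a numerical one. Under $(*)$, if $\dim M=r+1\geq2$, then
$$
m_0\leq \deg M\cdot d^r+O(d^{r-1}),
$$
with a constant depending only on $M$. The leading term cannot be lowered for any domain $M=S$ over an algebraically closed field.

Section 2 contains the main result. For $M=S=k[x_0,\dots,x_r]$ and an ideal satisfying $(*)$ with $r+1+c$ minimal generators,
$$
m_0\leq d^r-c.
$$
Thus the bound predicted by Eisenbud and Goto holds in every dimension and characteristic, and it holds whether or not $I$ defines an embedding.

Section 3 concerns arbitrary $\gm$-primary ideals of a polynomial ring. We prove a bound of order $d^{2r+1}$, which we do not claim to be optimal, and show that for $r=1$ the number $m_0$ can already have order $d^{3/2}$.

The use of an Eagon-Northcott complex to control a Fitting ideal comes from Gruson-Lazarsfeld-Peskine [1983]. Our presentation matrices are not linear, and applying the complex to them directly loses a factor of about $(r+1)/2$. We avoid this loss by selecting columns of low degree. That there are enough such columns follows from an inequality for Hilbert functions over complete intersections, which we deduce from the linear matrix factorizations of Backelin-Herzog [1989].

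\section{The Leading Term for Ideals Generated in One Degree}

Extending the field changes none of our invariants, so we take $k$ algebraically closed throughout the paper. In this section $M$ is concentrated in non-negative degrees, $\dim M=r+1\geq2$, and $\rho=\reg M$.

\begin{theorem}\label{general}
There is a constant $C$, depending only on $M$, such that for every ideal $I$ satisfying $(*)$,
$$
\reg I^mM=dm+e\quad\hbox{for all}\quad m\geq\deg M\cdot d^r+Cd^{r-1}.
$$
\end{theorem}

For the proof we may assume that $S$ is a polynomial ring. Let $V=I_d$ and give $P=\Sym V$ its standard grading. The module $M$ is finite over $P$, and its support $X\subset\Proj P$ has dimension $r$. A closed point $p\in X$ corresponds to a hyperplane $V_p\subset V$. Consider the graded $P$-module
$$
E=\bigoplus_{j\geq1}(M/I^jM)_{jd+e}=\bigoplus_{j\geq1}M_{jd+e}/V^jM_e .
$$
If $m\geq1$ and $dm+a>\rho$, the sequence $0\to I^mM\to M\to M/I^mM\to0$ shows that $\reg I^mM\leq dm+a$ if and only if $M_{dm+a}=V^mM_a$. This equality passes from $m$ to $m+1$, because it gives $M_{d(m+1)+a}=V^mM_{d+a}\subset VM_{dm+a}$. Hence it never holds with $a=e-1$. It follows that $E$ has finite length and that
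\begin{equation}\label{criterion}
\reg I^mM=dm+e\iff E_m=0,\qquad\hbox{provided } dm+e\geq\rho+2.
\end{equation}

We shall use a standard consequence of the hypercohomology spectral sequences. If $C_\bullet$ is a bounded complex of finitely generated graded $S$-modules, with $C_i=0$ for $i<0$ and with homology of dimension at most 1, then
\begin{equation}\label{spectral}
\End H^0_\gm(H_0(C_\bullet))\leq\max_i\ \End H^i_\gm(C_i).
\end{equation}

The first step bounds $E$ by data attached to one point of $X$ at a time.

\begin{proposition}\label{columns}
Suppose $E\neq0$. Set
$$
\eta_j=\max_{p\in X}\dim_k(E/V_pE)_j,\qquad J=\max\{j\mid\eta_j\neq0\},\qquad K=\sum_{j=1}^J(\eta_j+r).
$$
Then $E_m=0$ whenever $dm+e\geq dK+\rho-r$.
\end{proposition}

\begin{proof}
Let $F\to E$ be a minimal free cover over $P$, of rank $g$ and with kernel $U$. Let $g_j$ be the number of basis elements of $F$ of degree at most $j$, so that $g_0=0$ and $g_J=g$. Write $F(p)$ for the fiber at $p$ of the vector bundle associated to $F$, and $U_j(p)\subset F(p)$ for the span of the values of the elements of $U_j$. Then $U_j(p)\subset U_{j+1}(p)$ and $\dim U_j(p)=g_j-\dim(E/V_pE)_j$. Therefore the numbers
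$$
a_j:=g_j-\eta_j=\min_{p\in X}\dim U_j(p)
$$
satisfy $0=a_0=a_1\leq a_2\leq\dots\leq a_{J+1}=g$.

Choose $a_j-a_{j-1}$ general elements of $U_j$ for $2\leq j\leq J+1$, and $r$ further general elements of $U_{J+1}$. They define a map $\psi:F'\to F$ from a free module of rank $g+r$.

We claim that $\psi$ is surjective at every point of $X$. Consider pairs $(p,\xi)$ with $p\in X$ and $\xi\subset F(p)$ a hyperplane. To such a pair attach the largest $j$ with $U_j(p)\subset\xi$; thus $1\leq j\leq J$. The pairs with a given $j$ form a constructible set of dimension at most $r+g-a_j-1$. For each of them, the requirement that the image of $\psi(p)$ lie in $\xi$ imposes a nontrivial linear condition on each chosen element of degree greater than $j$. There are $g+r-a_j$ such elements, so a general choice meets the requirement for no pair.

The sum of the degrees of a basis of $F'$ exceeds that for $F$ by
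$$
\sum_{j=0}^{J}(g-a_j)+r(J+1)-\sum_{j=0}^{J}(g-g_j)=K+r.
$$
The Eagon-Northcott complex of $\psi$ has terms $C_0=P$ and
$$
C_i=\textstyle\bigwedge^{g+i-1}F'\otimes(\Sym_{i-1}F)^*\otimes\bigwedge^gF^*,\qquad1\leq i\leq r+1.
$$
The generators of $F'$ have degree at least 2, and those of $F$ have degree at least 1. So $C_i$ is generated in degrees at most
$$
K+r-2(r+1-i)-(i-1)=K-r-1+i.
$$
This holds for $i=0$ too, since $K\geq r+1$. By the claim, $C_\bullet\otimes_PM$ has homology of finite length. Let $\mathfrak a\subset P$ be the ideal of maximal minors of $\psi$. From (\ref{spectral}) we get
$$
\End M/\mathfrak aM\leq\max_{0\leq i\leq r+1}\{d(K-r-1+i)+\rho-i\}=dK+\rho-r-1.
$$
Thus $M_{dm+e}=\sum_i\mathfrak a_iM_{d(m-i)+e}$ for $m$ as in the statement. The summands with $i\geq m$ lie in $I^mM$ because $V\subset I$. The others do because $\mathfrak a$ annihilates $E$.
\end{proof}

To estimate the $\eta_j$ we compare arbitrary forms with pure powers. Set
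$$
D=d^r,\qquad\sigma=r(d-1),\qquad\sum_ib_it^i=(1+t+\dots+t^{d-1})^r,\qquad h(u)=\sum_{i\leq u}b_i.
$$
The sequence $b_0,\dots,b_\sigma$ is symmetric and unimodal. The normalized matching property of a product of chains (Anderson [1987], Chapter 4) says that, for any quotient $T$ of $k[z_1,\dots,z_r]/(z_1^d,\dots,z_r^d)$ by a monomial ideal, $\dim T_i/b_i$ is weakly decreasing for $0\leq i\leq\sigma$.

\begin{lemma}\label{matching}
Let $w_1,\dots,w_r\in S$ be forms of degree $d$.
\begin{enumerate}
\item For some $n$ there are commuting $n\times n$ matrices $z_1,\dots,z_r$ of linear forms with $z_i^d=w_i\cdot\mathrm{Id}$.
\item Let $M'$ be a finitely generated module in non-negative degrees such that $M'/(w)M'$ has finite length, and let $G$ be a graded quotient of a finite direct sum of copies of $M'/(w)M'$. Then
$$
\dim G_{\leq u}\geq\dim_k G\cdot h(u-\reg M')/D\quad\hbox{for all }u.
$$
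If $\reg M'=0$, then $G_i=0$ for $i>\sigma$, and $\dim G_i/b_i$ is weakly decreasing for $0\leq i\leq\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is essentially in Backelin-Herzog [1989]; we recall the construction. A product of $d$ linear forms is the $d$-th power of a cyclic $d\times d$ matrix having these forms as entries. To pass to sums, let $\omega\in k$ be a root of the $d$-th cyclotomic polynomial, let $\alpha$ be the cyclic permutation matrix of size $d$, and let $\beta=\mathrm{diag}(1,\omega,\dots,\omega^{d-1})$. Then $\beta\alpha=\omega\alpha\beta$, and the Gaussian binomial coefficients $\binom di_\omega$ vanish for $0<i<d$. Hence
$$
(z\otimes1\otimes\alpha+1\otimes z'\otimes\beta)^d=z^d\otimes1\otimes1+1\otimes z'^d\otimes1.
$$
So every $w_i$ has a $d$-th root. Letting the roots act on different tensor factors makes them commute.

For part 2, these matrices make $M'^{\,n}$ a finitely generated graded module over the polynomial ring $k[z_1,\dots,z_r]$. Its local cohomology is computed by the \v Cech complex on the $z_i^d=w_i$, so its regularity over this ring is $\reg M'$. Hence $G^n$ is a module over $k[z]/(z_1^d,\dots,z_r^d)$ generated in degrees between $0$ and $\reg M'$. Passing to an initial module, we see that $G^n$ has the Hilbert function of a direct sum of modules $T(-a)$, with $T$ a monomial quotient and $0\leq a\leq\reg M'$. Both assertions now follow from the normalized matching property.
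\end{proof}

In characteristic zero the monotonicity also follows from the Eisenbud-Green-Harris conjecture, a proof of which is announced in OpenAI [2026]. The title of that preprint suggested the use of commuting forms with noncommutative coefficients; we do not use its results.

\begin{proof}[Proof of Theorem \ref{general}]
By (\ref{criterion}) and Proposition \ref{columns} we may assume $E\neq0$, and it suffices to bound $K$. Fix $p\in X$. Choose general elements $w_1,\dots,w_r\in V_p$, $s\in V$ and $x\in S_1$, and put
$$
R=M/(w)M,\qquad L=V_pR,\qquad Q=R/L=M/V_pM.
$$
The modules $R$ and $Q$ have dimension one, and each of $s,x$ is a parameter on them. Let $\tau=\deg Q\geq1$. For $j\geq1$ and $t=jd+e$ we have $(E/V_pE)_j=Q_t/s^jQ_e$. The dimension of $s^jQ_e$ weakly decreases with $j$, and it is eventually $\tau$ because $E$ has finite length. Thus
\begin{equation}\label{fiber}
\dim(E/V_pE)_j\leq\dim Q_t-\tau=\dim R_t-(\dim L_t+\tau).
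\end{equation}
This is at most $\dim H^0_\gm(Q)_t$. Applying (\ref{spectral}) to the Koszul complex of $V_p$ on $M$, we find $Jd+e\leq\rho+(r+1)(d-1)$. Since $e\geq0$, it follows that $J\leq\rho+r+1$.

The module $\bar L=L/H^0_\gm(L)$ is free over $k[x]$ of rank $\deg R-\tau$. Lemma \ref{matching} applies to $G=(\bar L/x\bar L)(d)$ and $M'=M/xM$, which has regularity at most $\rho$. As $\deg R\geq D\deg M$, we obtain
$$
\dim L_t+\tau\geq(\deg R-\tau)\frac{h(t-d-\rho)}D+\tau\geq\deg M\cdot h(t-d-\rho).
$$

As in the proof of the lemma, $M^n$ is a module over $k[x,z_1,\dots,z_r]$ generated in degrees between $0$ and $\rho$. Its rank is $n\deg M$, so some $n\deg M$ of its generators span a free submodule $\Phi$. The inequality $n\dim R_t\leq\dim(\Phi/(w)\Phi)_t+\dim(M^n/\Phi)_t$ gives
$$
\dim R_t\leq\deg M\cdot h(t)+\epsilon(t),\qquad\epsilon(t):=\dim M_t-\deg M\binom{t-\rho+r}r,
$$
where the binomial coefficient is read as zero for $t<\rho$. Consequently
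$$
\eta_j\leq\deg M\,\bigl(h(t)-h(t-d-\rho)\bigr)+\epsilon(t).
$$
The function $\epsilon$ depends only on $M$ and is $O(t^{r-1})$. The sum of the $b_i$ over any residue class modulo $d$ is $d^{r-1}$. Summing over $1\leq j\leq J$ therefore gives $K\leq\deg M\cdot(d+\rho)d^{r-1}+O(d^{r-1})$.
\end{proof}

\begin{example}\label{secant}
The leading term is optimal. Let $M=S$ be a domain. General forms $g_1,\dots,g_r$ of degree $d-1$ cut out a reduced set $Z\subset\Proj S$ of $\deg S\cdot(d-1)^r$ points. Choose $f,f'\in S_d$ such that $f$ has no zero on $Z$ and $f'/f$ is injective on $Z$, and let $I$ be generated by
$$
V=g_1S_1+\dots+g_rS_1+kf+kf'.
$$
The map defined by $V$ sends $Z$ injectively to a line and embeds the complement of $Z$ in the complement of that line. It is unramified along $Z$, where the $g_i$ generate the maximal ideals. So it is a closed embedding, and $e=0$. Suppose $m=|Z|-2\geq1$. Then $Z$ imposes $|Z|$ conditions on $S_{dm}$ but at most $m+1$ on $V^m$. Hence, for large $d$ (and for all $d\geq2$ if $S$ is a polynomial ring),
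$$
m_0\geq\deg S\cdot(d-1)^r-1.
$$
\end{example}

\section{Polynomial Rings and the Eisenbud-Goto Bound}

In this section $M=S=k[x_0,\dots,x_r]$ with $r\geq1$.

\begin{theorem}\label{main}
If $I$ is an $\gm$-primary ideal minimally generated by $r+1+c$ forms of degree $d$, then $\reg I^m=dm+e$ for all $m\geq d^r-c$.
\end{theorem}

\begin{corollary}
If $X\subset\PP^{r+c}$ is the image of $\PP^r$ under a nondegenerate closed embedding given by forms of degree $d\geq2$, then $\reg X\leq\deg X-\codim X+1$.
\end{corollary}

\begin{proof}[Proof of the Corollary]
Here $e=0$. For $m=D-c$ the theorem gives $H^1(\mathcal I_X(m))=E_m=0$. It remains to see that $H^r(\mathcal O_{\PP^r}(d(m-r)))=0$, that is, $m\geq\sigma/d$. Since $c+1\leq\dim S_d-r=h(d)$, we have $m\geq D-h(d)+1\geq\max\{1,\sigma-d+1\}\geq\sigma/d$.
\end{proof}

The theorem is trivial for $d=1$, so let $d\geq2$. The argument of Section 1 already gives $\sum\eta_j\leq D$. To absorb the remaining term $rJ$ of $K$, and to gain $c$, we must measure the slack in that estimate.

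Keep the notation $w,s,x,R,L,Q,\tau$ attached to a point $p\in X$. Now $R$ is a one-dimensional complete intersection with Hilbert function $h$, and $L$ is an ideal generated by $c$ independent forms of degree $d$. With $G=(L/xL)(d)$, set
$$
\Sigma_p(u)=\tau+\dim L_{u+d}-h(u)=\tau+\sum_{i\leq u}(\dim G_i-b_i).
$$
This function is determined by the Hilbert function of $Q$, so it does not depend on $w$. By Lemma \ref{matching}, \emph{$\Sigma_p(u)$ is a concave function of $h(u)$ for $-1\leq u\leq\sigma$}. We have
$$
\Sigma_p(-1)=\tau\geq1,\qquad\Sigma_p(0)=\tau+c-1\geq c,\qquad\Sigma_p(u)=0\ \hbox{ for }u\geq\sigma.
$$
In particular $\Sigma_p(u)\geq1$ for $-1\leq u<\sigma$. With $u_j=(j-1)d+e$, inequality (\ref{fiber}) reads
\begin{equation}\label{slack}
\dim(E/V_pE)_j\leq h(u_j+d)-h(u_j)-\Sigma_p(u_j).
\end{equation}
The right side is not positive if $u_j\geq\sigma-1$. Thus, if $E\neq0$,
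\begin{equation}\label{range}
(J-1)d+e\leq\sigma-2.
\end{equation}

By concavity it is enough to estimate $\Sigma_p$ near the two ends of its range. The next two lemmas serve this purpose. Set $\nu=\lfloor d/(d-1)\rfloor$, so that $\nu=2$ for $d=2$ and $\nu=1$ otherwise.

\begin{lemma}\label{low}
Let $A$ be the quotient of $S$ by a regular sequence of forms of degree $d$, and let $0\neq y\in A_d$.
\begin{enumerate}
\item At most $\nu$ independent linear forms annihilate $y$.
\item If $d\geq3$ and $r\geq2$, then $\dim yA_2\geq\binom{r-1}2$.
\item If $y'\in A_d$ is independent of $y$, then $\dim(yA_1+y'A_1)$ is at least $2r-1$ for $d\geq4$, at least $2r-2$ for $d=3$, and at least $2r-4$ for $d=2$.
\end{enumerate}
\end{lemma}

For quadrics, G\"unt\"urk\"un-Hochster [2020] prove a sharper form of part 3.

\begin{proof}
Let $T$ be a graded Cohen-Macaulay $S$-module of codimension $\gamma$. Dualizing its resolution gives $\Hom(T,A)\cong\Tor_\gamma^S(\Ext_S^\gamma(T,S),A)$. The module $\Ext_S^\gamma(T,S)$ lives in degrees at least $-\gamma-\reg T$. Computing the Tor with the Koszul resolution of $A$, we conclude that
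\begin{equation}\label{hom}
\Hom(T,A)_d\neq0\quad\Longrightarrow\quad\gamma(d-1)\leq d+\reg T.
\end{equation}
Part 1 is the case where $T$ is $S$ modulo $\gamma$ linear forms. If $T$ is $S$ modulo a regular sequence of $\gamma$ quadrics, then $\reg T=\gamma$, and (\ref{hom}) gives $\gamma\leq3$ for $d\geq3$. So $S$ modulo the quadrics annihilating $y$ has dimension at least $r-2$, which proves part 2.

For part 3, let the columns of a $2\times\kappa$ matrix of linear forms be a basis of the linear syzygies of $(y,y')$. By part 1, the entries of any nonzero combination of the two rows span a space of dimension at least $\kappa-\nu$. The locus where the rank is less than 2 is a union, indexed by $\PP^1$, of the linear spaces defined by these entries. It therefore has codimension at least $\gamma:=\kappa-\nu-1$. If $\gamma\geq1$, then $\gamma+1$ general combinations of the columns form a matrix that drops rank in codimension $\gamma$. By the Buchsbaum-Rim complex its cokernel $T$ is Cohen-Macaulay of codimension $\gamma$, with $\reg T\leq1$. Now (\ref{hom}) gives $\gamma\leq(d+1)/(d-1)$. So $\kappa\leq3,4,6$ in the three cases, and the dimension in question is $2r+2-\kappa$.
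\end{proof}

\begin{lemma}\label{high}
Suppose that $d+e\leq\sigma-2$.
\begin{enumerate}
\item If $c\geq2$, then $\Sigma_p(\sigma-2)\geq r+1-\nu$.
\item If $e=0$, then $c\geq r$ and $\Sigma_p(\sigma-2)=r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R$ is Gorenstein, $\Hom_R(-,R)\cong\Hom_{k[x]}(-,k[x])(-\sigma)$. Hence $\Omega:=\Hom_R(L,R)_{1-d}$ has dimension $\dim G_{\sigma-1}+\dim G_\sigma$. As $b_{\sigma-1}+b_\sigma=r+1$,
$$
\Sigma_p(\sigma-2)=r+1-\dim\Omega.
$$
An element $\phi\in\Omega$ is determined by its restriction $L_d\to R_1=S_1$, and it satisfies $\phi(y)y'=\phi(y')y$ for all $y,y'\in L$.

We first prove part 1. Since $s^jQ_e=Q_{jd+e}$ for large $j$, the free $k[x]$-module $Q/H^0_\gm(Q)$ has dimension $\tau$ in degree $e$, and so is generated in degrees at most $e$. By duality, $0:_RL=\Hom_R(Q,R)$ lives in degrees at least $\sigma-e>2$. For $\phi,\psi\in\Omega$ and $y,y'\in L_d$, the identity above shows that the quadric
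\begin{equation}\label{minor}
\phi(y)\psi(y')-\phi(y')\psi(y)\in S_2
\end{equation}
annihilates $L$. It therefore lies in $W:=(w_1,\dots,w_r)_2$. Note that $W=0$ for $d\geq3$, and that $S_1\otimes W\to S_3$ is always injective.

Suppose $\Omega\neq0$. Fix $y\in L_d$ such that $\Lambda=\{\phi(y)\mid\phi\in\Omega\}$ is nonzero, and let $\Omega'=\{\phi\mid\phi(y)=0\}$.

If $\Omega'\neq0$, let $\Lambda'$ be the span of the values of its elements on $L_d$. By (\ref{minor}), $\Lambda\Lambda'\subset W$. Hence $d=2$, and since $W$ has no linear syzygies, $\dim\Lambda=\dim\Lambda'=1$. Write $\Lambda'=k\ell$. For $0\neq\phi\in\Omega'$, the kernel of $\phi$ on $L_d$ is a hyperplane annihilated by $\ell$. As $\ell L\neq0$, this hyperplane does not depend on $\phi$. So $\dim\Omega'=1$ and $\dim\Omega=2=\nu$.

If $\Omega'=0$ and $\dim\Omega>\nu$, choose $\phi_0,\dots,\phi_\nu$ such that the forms $\ell_i=\phi_i(y)$ are independent. For any $y'\in L_d$ the quadrics $q_{ij}=\ell_i\phi_j(y')-\ell_j\phi_i(y')\in W$ are zero. This is clear for $d\geq3$, and for $d=2$ it follows from the relation $\ell_0q_{12}-\ell_1q_{02}+\ell_2q_{01}=0$. Thus the vector $(\phi_i(y'))_i$ is a scalar multiple of $(\ell_i)_i$. Since $c\geq2$, it is zero for some $y'\neq0$. Then all the $\ell_i$ annihilate $y'$, contradicting Lemma \ref{low}.1. This proves part 1.

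In part 2, $V$ defines an embedding of $\PP^r$. The center of the corresponding projection of the Veronese variety misses the secant variety, which has dimension $2r$ for $d=2$ and $2r+1$ for $d\geq3$. So $c\geq r$, with equality only if $d=2$. Also, $V_p$ cuts out a single reduced point $o\in\PP^r$.

To compute $\Sigma_p$ we may pass to a purely transcendental extension of $k$ and take the $w_i$ to be generic combinations of a basis of $V_p$. They generate the maximal ideal at $o$. Away from $o$, their zero scheme is the generic fiber, over the space of coefficients, of the total space of a vector bundle on $\PP^r\setminus\{o\}$. It is nonempty as $D>1$, and hence integral. Thus $R$ is reduced with two minimal primes, the ideal $\gp$ of $o$ and one other prime $\gp'$. The ideal $\gp=0:\gp'$ embeds in the domain $R/\gp'$.

Suppose $0\neq\phi\in\Omega$. Both $L$ and $\phi(L)$ are annihilated by $\gp'$, so both lie in $\gp$. The identity $\phi(y)y'=\phi(y')y$ then shows that $\phi$ is injective. Since $\dim\gp_1=r\leq c$, we get $c=r$, $d=2$ and $\phi(L)=\gp$. As $R/\gp$ is a maximal Cohen-Macaulay module, $\Ext^1_R(R/\gp,R)=0$, so $\phi^{-1}$ is multiplication by a linear form $\ell$. Hence $V_p\subset(w,\ell)$, and the restriction of $V$ to the hyperplane $\ell=0$ has dimension at most $r+1$. But embedding this hyperplane takes at least $2r-1$ quadrics, and our hypothesis gives $r=\sigma\geq4$. This contradiction shows $\Omega=0$.
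\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A=R/sR$, and set
$$
\lambda_i=\dim(IA)_{d+i},\qquad v_i=\dim(IR)_{d+i}=h(i)+\lambda_i.
$$
These numbers do not depend on $p$. The ideal $IR$ is free of rank $D$ over $k[x]$, and $IR/xIR$ is generated over $S$ in degree $d$. So the $v_i$ increase strictly from $v_0=c+1$ until they reach $D$, and then stay constant. In particular $D-c\geq1$, and by (\ref{criterion}) we may assume $E\neq0$. Then $c\geq1$, since for $c=0$ we have $\tau=D$ and (\ref{fiber}) gives $E=0$.

By Proposition \ref{columns}, $m_0\leq K-\lfloor(r+e)/d\rfloor$. We have $\eta_1=h(d+e)-v_e$. Put $\Sigma_j=\min_p\Sigma_p(u_j)$ and sum (\ref{slack}) over $2\leq j\leq J$. This gives $m_0\leq D-c-\Delta$, where
$$
\Delta=\bigl(D-h(Jd+e)\bigr)+(v_e-c-r)+\Bigl\lfloor\frac{r+e}d\Bigr\rfloor+\sum_{j=2}^J(\Sigma_j-r).
$$
We treat one case directly and show that $\Delta\geq0$ in all the others. Note that $D-h(u)\geq\max\{0,\sigma-u\}$ for $u\geq0$.

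\smallskip\noindent
\emph{Case 1: $e=c=1$.} Write $P=P'[y]$, where $P'$ is generated by $r+1$ elements of $V$ forming a regular sequence in $S$. The module $\bigoplus_{j\geq0}S_{jd+1}$ is free of rank $D$ over $P'$, with $r+1$ basis elements in degree $0$. Over $P$ it is presented by the characteristic matrix of $y$. Deleting the rows of degree $0$ and cancelling unit entries gives a presentation of $E$ with $r+1$ more columns than rows, in which the sum of the column degrees exceeds that of the row degrees by $D$. The smallest row degree is 1, because $E_1=0$ would imply $E=0$. Since $E$ has codimension $r+2$, its minimal resolution is the Buchsbaum-Rim complex, whose last term has top generator degree $D-r$. Therefore $\End E=D-2r-2$, and $m_0=D-2r-1$.

\smallskip\noindent
\emph{Case 2: $J=1$.} As $\eta_1>0$, we have $v_e<D$ and hence $v_e\geq c+1+e$. For $r=1$ this gives $\Delta\geq0$. For $r\geq2$,
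$$
\Delta\geq(\sigma-d-e)+(1+e-r)+\lfloor r/d\rfloor=(r-1)(d-2)-1+\lfloor r/d\rfloor\geq0.
$$

\smallskip
From now on $J\geq2$. By (\ref{range}) we have $J\leq r$ and $d\leq u_j\leq\sigma-2$ for $2\leq j\leq J$, and Lemma \ref{high} applies. Apply Lemma \ref{matching}, with $r+1$ forms in place of $r$, to the quotient $S/I$ of $A$. The Hilbert function of $A$ is symmetric and unimodal with top degree $\sigma+d-1>2d+e$, so
\begin{equation}\label{lambda}
\lambda_i\geq c\cdot\dim A_{d+i}/\dim A_d\geq c\qquad\hbox{for }0\leq i\leq e.
\end{equation}

\smallskip\noindent
\emph{Case 3: $e=0$.} We have $\Sigma_p(0)\geq r$ and $\Sigma_p(\sigma-2)=r+1$. Concavity gives $\Sigma_j>r$, hence $\Sigma_j\geq r+1$. Also $D-h(Jd)\geq\lceil\sigma/d\rceil-J$. Thus
$$
\Delta\geq(\lceil\sigma/d\rceil-J)+(1-r)+\lfloor r/d\rfloor+(J-1)=0.
$$

\smallskip\noindent
\emph{Case 4: $e\geq2$.} By (\ref{lambda}), $v_e\geq h(2)+c$. If $d=2$, then $2J\leq r-2$ and
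$$
\Delta\geq h(2)-rJ=1+r+\tbinom r2-rJ>0.
$$
If $d\geq3$ and $c\geq r$, then $\Sigma_p(0)$ and $\Sigma_p(\sigma-2)$ are at least $r$. Hence $\Sigma_j\geq r$ and $\Delta>0$. If $d\geq3$ and $c<r$, Lemma \ref{low}.2 gives $v_e\geq v_2\geq\binom{r+2}2+\binom{r-1}2=r^2+2$. As $\Sigma_j\geq1$,
$$
\Delta\geq r^2+2-(2r-1)-(r-1)^2>0.
$$

\smallskip\noindent
\emph{Case 5: $e=1$ and $c\geq2$.} Write $\lambda=\lambda_1$. Since $L$ maps onto $IA$, we have $\Sigma_p(1)\geq\lambda-r$. Set $\theta=\min\{r-c,\,2r-\lambda\}$. Then one of $\Sigma_p(0),\Sigma_p(1)$ is at least $r-\theta$. Concavity and Lemma \ref{high}.1 give $\Sigma_j\geq r-\max\{\theta,\nu-1\}$, so by (\ref{range})
$$
\Delta\geq\lambda+1-c+\Bigl\lfloor\frac{r+1}d\Bigr\rfloor-\frac{\sigma-3}d\,\max\{\theta,\nu-1\}.
$$
If $\theta\leq\nu-1$, this is positive, because $\lambda\geq c$ and the subtracted term is $0$ for $d\geq3$ and $(r-3)/2$ for $d=2$. Otherwise $c\leq r-1$ and $\lambda\leq2r-\nu$, and we use Lemma \ref{low}.3.
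\begin{itemize}
\item For $d\geq4$ we have $\lambda\geq2r-1$ and $\theta\leq1$, so $\Delta\geq(r+1)-r>0$.
\item For $d=3$ we have $\lambda\geq2r-2$ and $\theta\leq2$, so $\Delta\geq r+(r-1)/3-2(2r-3)/3>0$.
\item For $d=2$ we have $\lambda\geq2r-4$ and $\theta\leq4$, and (\ref{range}) gives $r\geq5$. By (\ref{lambda}), $c(r-1)/3\leq\lambda\leq2r-2$, so $c\leq6$. Hence $\Delta\geq(2r-4)+1-6+3-2(r-3)=0$.\qedhere
\end{itemize}
\end{proof}

\begin{example}
For $r=1$ the bound is attained whenever $2\leq c\leq d-1$. Take $V=gS_{c-1}+kf+kf'$, with $g,f,f'$ general of degrees $d-c+1,d,d$, and argue as in Example \ref{secant}.

For $r=2$ and $d\geq3$, let $I$ be generated by four general forms. Collinear subschemes of length 3 of $\PP^2$ form a family of dimension 5, and subschemes of length 4 form one of dimension 8. Requiring such a scheme to lie in a fiber imposes 6, respectively 9, conditions on the forms. So every fiber imposes independent conditions on linear forms, which means that $e\leq1$. As $c=1<r$, the map is not an embedding, and $e=1$. Since $(S/I)_{d+1}\neq0$, Case 1 gives $m_0=d^2-5$, within 4 of the bound.

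For arbitrary $r$ and $d\geq2$, the largest possible $m_0$ lies between $(d-1)^r-1$ and $d^r-1$. We do not determine it exactly.
\end{example}

\section{Generators of Several Degrees}

Let $I$ be any homogeneous $\gm$-primary ideal of $S=k[x_0,\dots,x_r]$, with $r\geq1$. The slope $d$ is then the least degree such that $I_d$ generates an $\gm$-primary ideal, $e\geq0$, and the sequence $\reg I^m-dm$ is weakly decreasing for $m\geq r+1$; see Berlekamp [2012] and Chardin [2015]. If $d=1$ then $I=\gm$, so we assume $d\geq2$.

\begin{proposition}
With these hypotheses, $m_0\leq(r+1)(d-1)d^r(d^r+r)$.
\end{proposition}

\begin{proof}
Let $V$ be spanned by a regular sequence of $r+1$ forms in $I_d$, and put $E=\bigoplus_{j\geq1}(S/I^j)_{jd+e}$. This is a module of finite length over $\Sym V$, and the proof of Proposition \ref{columns} applies to it unchanged. By the monotonicity just quoted, it is enough to bound $K$. For a point $p$, let $R=S/(V_p)$ and $s\in V\setminus V_p$. Then $(E/V_pE)_j=(R/I^jR)_{jd+e}$, so $\eta_j\leq D$. It remains to show $J\leq J_0:=(r+1)(d-1)D$.

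Since $I\supset(V)$, we have $e\leq\sigma$, and the minimal generators $f_i$ of $I$ have degrees at most $d+\sigma$. Each graded component of $R[1/s]$ has dimension $D$. Because $E$ has finite length, $R[1/s]_e$ is spanned by products of variables and elements $f_i/s$. These factors have degrees between $1-d$ and $\sigma$. Order the factors of such a product by taking one of negative degree whenever the partial product has positive degree and such a factor remains, and one of non-negative degree otherwise. All partial products then have degree in $[2-d,\sigma]$.

Let $T_j$ be the span of all products of at most $j$ factors whose partial products have degree in this interval. The $T_j$ form an increasing chain of graded subspaces of a space of dimension $J_0$, and $T_j=T_{j+1}$ implies $T_{j+1}=T_{j+2}$. Hence $R[1/s]_e\subset T_{J_0}$. For $j\geq J_0$ we conclude that $R_{jd+e}\subset s^jR[1/s]_e\subset I^jR$.
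\end{proof}

\begin{example}
A bound of order $d^r$ is impossible here. Let $r=1$, $a\geq3$ and $d=\binom{a+2}2-1$. Let $I=(s,t,f)$, where $s,t,f$ are general binary forms of degrees $d,d,d+1$. We claim that
$$
m_0\geq\binom{a+1}3\sim\frac{\sqrt2}3\,d^{3/2}.
$$

Consider the variety, of dimension $2d$, of pairs $(Z,z)$ with $Z\subset\PP^1$ a divisor of degree $d$ and $z\in H^0(\mathcal O_Z(1))$. Each pair gives an embedding $(x_0:x_1:z)$ of $Z$ in $\PP^2$. Call the pair special if $Z$ lies on a pencil of curves of degree $a$. We first check that the special pairs have codimension at least 2. The pairs with $Z$ nonreduced form an irreducible divisor. Its general member, a tangent vector together with general points, is not special. Reduced schemes on a pencil without fixed part depend on at most $2d-2$ parameters, this being the dimension of the Grassmannian of pencils. Finally, suppose that the fixed part has degree $b$ with $0<b<a$, and that $i$ of the points lie off it. Set $\beta=\binom{a-b+2}2-2$. The number of parameters is at most
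$$
\tbinom{b+2}2-1+(d-i)+\min\{2i,2\beta\}\leq\tbinom{b+2}2-1+d+\beta=2d-1-b(a-b)\leq2d-2.
$$

A triple $(s,t,f)$ with $s,t$ coprime and a point of $\PP^1$ determine a pair: $Z$ is the fiber of $(s:t)$ over the point, and $z$ is $f/s$, or $f/t$ if $s$ vanishes on $Z$. For a fixed point, this map from triples to pairs is surjective with fibers of constant dimension. So a general triple gives no special pair. Then the forms of degree $a$ in $x_0,x_1,z$ span $H^0(\mathcal O_Z(a))$ for every fiber $Z$. This says that the $k[s,t]$-module $\bigoplus_m(S/I^m)_{dm+a}$ has finite length, so $e\leq a$.

Thus for $m\geq\max\{m_0,a\}$ we have $S_{dm+a}=\sum_{j=0}^af^j\langle s,t\rangle^{m-j}S_{a-j}$, and
$$
dm+a+1\leq\sum_{j=0}^a(m-j+1)(a-j+1)=(m+1)(d+1)-\binom{a+2}3.
$$
This inequality is equivalent to $m\geq\binom{a+1}3$. Since $\binom{a+1}3>a$, the claim follows.
\end{example}

\section*{References}
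{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

I. Anderson [1987], \emph{Combinatorics of Finite Sets}, Oxford University Press.

J. Backelin and J. Herzog [1989], On Ulrich-modules over hypersurface rings, in \emph{Commutative Algebra}, MSRI Publ. 15.

D. Bayer and D. Mumford [1993], What can be computed in algebraic geometry?, in \emph{Computational Algebraic Geometry and Commutative Algebra}, Cambridge University Press.

D. Berlekamp [2012], Regularity defect stabilization of powers of an ideal, Math. Res. Lett. 19; arXiv:1105.2260.

S. Bisui, H. T. H\`a and A. C. Thomas [2020], Fiber invariants of projective morphisms and regularity of powers of ideals, Acta Math. Vietnam. 45.

M. Chardin [2015], Regularity stabilization for the powers of graded $\mathfrak M$-primary ideals, Proc. Amer. Math. Soc. 143; arXiv:1310.4727.

S. D. Cutkosky, J. Herzog and N. V. Trung [1999], Asymptotic behaviour of the Castelnuovo-Mumford regularity, Compositio Math. 118.

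D. Eisenbud and S. Goto [1984], Linear free resolutions and minimal multiplicity, J. Algebra 88.

D. Eisenbud and J. Harris [2010], Powers of ideals and fibers of morphisms, Math. Res. Lett. 17.

D. Eisenbud and B. Ulrich [2012], Notes on regularity stabilization, Proc. Amer. Math. Soc. 140; preprint version, Stabilization of the regularity of powers of an ideal, arXiv:1012.0951.

L. Gruson, R. Lazarsfeld and C. Peskine [1983], On a theorem of Castelnuovo, and the equations defining space curves, Invent. Math. 72.

S. G\"unt\"urk\"un and M. Hochster [2020], The Eisenbud-Green-Harris conjecture for defect two quadratic ideals, Math. Res. Lett. 27.

J. Herzog and T. Hibi [2003], Castelnuovo-Mumford regularity of simplicial semigroup rings with isolated singularity, Proc. Amer. Math. Soc. 131.

V. Kodiyalam [2000], Asymptotic behaviour of Castelnuovo-Mumford regularity, Proc. Amer. Math. Soc. 128.

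S. Kwak [2000], Generic projections, the equations defining projective varieties and Castelnuovo regularity, Math. Z. 234.

S. Kwak and J. Park [2020], A bound for Castelnuovo-Mumford regularity by double point divisors, Adv. Math. 364; arXiv:1406.7404.

R. Lazarsfeld [1987], A sharp Castelnuovo bound for smooth surfaces, Duke Math. J. 55.

J. McCullough and I. Peeva [2018], Counterexamples to the Eisenbud-Goto regularity conjecture, J. Amer. Math. Soc. 31.

OpenAI [2026], Commuting division-coefficient forms and the Artinian Eisenbud-Green-Harris conjecture, preprint, github.com/openai/math.

N. V. Trung and H.-J. Wang [2005], On the asymptotic linearity of Castelnuovo-Mumford regularity, J. Pure Appl. Algebra 201.

T. N. Trung and G. Zhu [2026], Regularity and stabilization of integral closures of powers of homogeneous ideals, arXiv:2611.24686.

F. Yang [2026], A proof of the Eisenbud-Huneke-Ulrich conjecture, arXiv:2609.25385.

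}
\end{document}
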